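\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\bj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Stein's square function]{Sharp and dimension-free bounds\\ for Stein's square function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15, 42B25}
\keywords{Square function, Bochner--Riesz means, quaternionic Monge--Amp\`ere operator}

\begin{abstract}
We prove that the norm of Stein's square function $\cG^\alpha$ on $L^p(\R^d)$ is comparable, with absolute constants, to its $L^2$ norm $(\alpha/(2\alpha-1))^{1/2}$ for all $d\ge2$, $\alpha>1/2$ and $2\le p\le 2d/(d-1)$. For larger $p$ we obtain bounds independent of the dimension throughout the admissible range of $\alpha$. We also find the exact power of the logarithm in the square function estimate for thin annuli. The proofs adapt ideas from OpenAI's solution of the local smoothing conjecture. They rest on a quaternionic obstacle problem and an exact identity for the Schr\"odinger flow.
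\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. The Bochner--Riesz means of $f\in\mathcal S(\R^d)$ and the square function which Stein \cite{stein58} attached to them are
\[
\widehat{\cR^\alpha_tf}(\xi)=\Big(1-\frac{|\xi|^2}{t^2}\Big)_+^\alpha\widehat f(\xi),\qquad
\cG^\alpha f=\Big(\int_0^\infty|\partial_t\cR_t^\alpha f|^2\,t\,dt\Big)^{1/2}.
\]
For $2\le p<\infty$, the operator $\cG^\alpha$ can be bounded on $L^p$ only if
\begin{equation}\label{range}
\alpha>\max\Big(\frac12,\ \frac d2-\frac dp\Big);
\end{equation}
see \cite{lrs2}. The square function conjecture asserts the converse. Its decisive case is the exponent at which the two conditions meet,
\[p_d=\frac{2d}{d-1}.\]

Carbery \cite{ca} settled the planar case. For $d\ge3$, Christ \cite{ch} and Seeger \cite{se0} treated the Stein--Tomas range, and Lee, Rogers and Seeger \cite{lrs} reached $p\ge2+4/d$. Using multilinear restriction estimates, Lee \cite{lee} lowered the threshold to $2+3/d+O(d^{-2})$. Polynomial partitioning gave the further improvements of Gan, Jing and Wu \cite{gjw} and of Gan, Oh and Wu \cite{gow}. Recently OpenAI \cite{oa} proved the local smoothing conjecture for the wave equation in all dimensions; our references to that work follow the exposition of X.~Wang \cite{wa}. Local smoothing is known to imply the square function conjecture (see \cite{ks,lrs2}), so $\cG^\alpha$ is bounded in the whole range \eqref{range}.

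That argument does not give the size of the norm. The critical estimate of \cite{oa} loses a factor $(\log R)^{2/p_d}$ at frequency $R$ (see \cite[Theorem 1.2]{wa}). Summing it over the dyadic pieces of the multiplier costs $(\alpha-\frac12)^{-1/2-2/p_d}$, even before different frequency scales are combined, and the constants depend on $d$.

\subsubsection*{Square function estimate}
Plancherel's theorem gives $\|\cG^\alpha f\|_2^2=\frac{\alpha}{2\alpha-1}\|f\|_2^2$. Our main result shows that only an absolute constant is lost between $L^2$ and $L^{p_d}$.

\begin{thm}\label{main}
Let $d\ge2$.

{\rm(i)} There is an absolute constant $C$ such that, for $\alpha>1/2$ and $2\le p\le p_d$,
\[
\Big(\frac{\alpha}{2\alpha-1}\Big)^{1/2}\le\|\cG^\alpha\|_{L^p(\R^d)\to L^p(\R^d)}\le C\Big(\frac{\alpha}{2\alpha-1}\Big)^{1/2}.
\]

{\rm(ii)} If $p_d<p<\infty$, $\eps>0$ and $\alpha\ge d/2-d/p+\eps$, then $\|\cG^\alpha f\|_p\le C_{p,\eps}\|f\|_p$, where $C_{p,\eps}$ does not depend on $d$ or $\alpha$.
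\end{thm}

We do not determine the order of growth of $C_{p,\eps}$ as $\eps\to0$. For $p>2(d+1)/(d-1)$ and fixed $d$, endpoint results can be found in \cite{lrs2}.

Estimates for $\cG^\alpha$ are usually reduced to a square function over thin annuli. Fix a nonzero $\phi\in C_c^\infty(-1,1)$ and set
\[
S_\delta f=\Big(\int_1^2\Big|\phi\Big(\frac{\lambda+\Delta}{\delta}\Big)f\Big|^2d\lambda\Big)^{1/2},\qquad 0<\delta\le\tfrac12.
\]
Here a logarithm does occur, and we find its exact power.

\begin{thm}\label{thin}
There are $c_\phi,C_\phi>0$, depending only on $\phi$, such that for $d\ge2$ and $2\le p\le p_d$,
\[
c_\phi\Big(\log\frac1\delta\Big)^{(d-1)(\frac12-\frac1p)}\le\delta^{-1/2}\|S_\delta\|_{L^p\to L^p}\le C_\phi\Big(\log\frac1\delta\Big)^{(d-1)(\frac12-\frac1p)}.
\]
The upper bound holds for all $\delta\le1/2$, and the lower bound for $\delta\le\delta_0(d,\phi)$.
\end{thm}

At $p=p_d$ the power is $1/p_d$, half of that supplied by \cite{oa}. The lower bound also shows that, for $p>2$, Theorem \ref{main}(i) cannot be obtained by adding up the norms of dyadic pieces.

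\subsubsection*{Maximal estimate}
Theorem \ref{main} gives the order of the maximal Bochner--Riesz operator on the critical space.

\begin{cor}\label{maximal}
For $0<\alpha\le1$ and $2\le p\le p_d$ we have
$\|\sup_{t>0}|\cR^\alpha_tf|\|_p\le C\alpha^{-1}\|f\|_p$
with $C$ absolute. For $p=p_d$, already $\cR_1^\alpha$ has norm at least $c(d)\alpha^{-1}$.
\end{cor}

For related $L^4$ bounds for individual multipliers in the plane, see Carbery and Seeger \cite{cs}.

\subsubsection*{Radial multipliers}
The argument of Carbery, Gasper and Trebels \cite{cgt} yields a multiplier theorem in which neither the smoothness nor the constant depends on $d$.

\begin{cor}\label{radial}
Let $\chi_\circ\in C_c^\infty(0,\infty)$ be real and nonzero. For $1/2<\alpha\le1$ and $p_d'\le p\le p_d$,
\[
\|m(-\Delta)f\|_p\le C(\chi_\circ)\,(\alpha-\tfrac12)^{-1/2}\sup_{r>0}\|\chi_\circ\,m(r\,\cdot)\|_{L^2_\alpha(\R)}\|f\|_p.
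\]
\end{cor}

The factor $(\alpha-\frac12)^{-1/2}$ is the order of the constant in the embedding $L^2_\alpha(\R)\subset L^\infty$, so it is needed even for $p=2$.

\subsubsection*{About the paper}
Since $(p_d/2)'=d$, we have to integrate the square of a Schr\"odinger wave against a weight $w\in L^d(\R^d)$. In Section \ref{sec:pot} we attach to $w$ a potential on $\R^{3d}$ with a logarithmic singularity of strength $w(x)$ along $\R^d$. In Section \ref{sec:flow} we show that its average against a Gaussian transform of the wave is superharmonic on $\R^3$, apart from an explicit small term. Theorem \ref{main} and the corollaries are proved in Section \ref{sec:sq}, and Theorem \ref{thin} in Section \ref{sec:thin}.

The framework comes from \cite{oa}: two auxiliary variables for each coordinate, the quaternionic Monge--Amp\`ere operator, Gaussian filtering by imaginary translation, and a differential inequality in three time variables. Lemma \ref{identity} is a Schr\"odinger counterpart of the conserved current constructed there. In \cite{oa} the potential solves a Dirichlet problem whose data is the wave. Ours solves an obstacle problem and depends only on the weight and a scale parameter. There is then no boundary flux, and all time scales are treated together. No theorem of \cite{oa} is used. The arguments of Section \ref{sec:pot} are modelled on those of Bedford and Taylor \cite{bt} and B\l ocki \cite{bl} in complex analysis.

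\subsubsection*{Notations}
Unless a dependence is indicated, $C$, $c$ and the constants in $\lesssim$ and $\approx$ are absolute. In particular they do not depend on $d$. We write $\jp t=(1+t^2)^{1/2}$, $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and $D=-i\nabla$.

\section{Estimates for potentials}\label{sec:pot}

\subsection{Quaternionic Hessian}
We regard $\mathbb C=\R+i\R$ as a subfield of the quaternions $\mathbb H=\mathbb C+\bj\mathbb C$. Points of $\R^{3d}$ are written $X=(x,y,z)$, and $P=y+\bj z$. To $\Xi=(a,b,c)\in\R^{3d}$ we associate the column vector
\[q(\Xi)=b+ia+\bj c\in\mathbb H^d.\]
For a real function $v$, let $\cH v$ be the image of $\nabla^2v$ under the real linear map which sends $\Xi\otimes\Xi$ to $q(\Xi)q(\Xi)^*$. This is a quaternionic Hermitian $d\times d$ matrix. It increases with $\nabla^2v$, its trace is $\Delta_Xv$, and
\begin{equation}\label{chain}
\cH(h(v))=h'(v)\cH v+h''(v)\,q(\nabla v)q(\nabla v)^*.
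\end{equation}
The rotation $P\mapsto e^{\bj\theta}P$ acts by $q\mapsto e^{\bj\theta/2}qe^{\bj\theta/2}$, so it changes $\cH v$ by a unitary conjugation. A function is called \emph{invariant} if these rotations preserve it.

We use the following facts about the Moore determinant; see \cite[Theorems 1.1.8, 1.1.9 and 1.1.15]{al}. It is a real homogeneous polynomial of degree $d$ on Hermitian matrices, equal to the product of the eigenvalues, and $\det(QAQ^*)=\det A\det(QQ^*)$. Its polarization $\det(A_1,\dots,A_d)$ is nonnegative when all $A_k\ge0$. We write $A^{[k]}$ for an entry repeated $k$ times.

Since $\cH|P|^2=4I$, formula \eqref{chain} shows that $\Phi_a=\cH\log(a+|P|^2)$, $a>0$, satisfies
\begin{equation}\label{fs}
0<\Phi_a\le\frac{4I}{a+|P|^2},\quad \det\Phi_a=\frac{4^da}{(a+|P|^2)^{d+1}},\quad \int\det\Phi_a\,dP=\kappa_d:=\frac{(4\pi)^d}{d!}.
\end{equation}
We also need the standard integration by parts formula.

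\begin{lem}\label{sym}
If $v_0,\dots,v_d\in C^{1,1}_{\rm loc}(\R^{3d})$ and one of them has compact support, then $\int v_0\det(\cH v_1,\dots,\cH v_d)\,dX$ is symmetric in $v_0,\dots,v_d$.
\end{lem}

\begin{proof}
By truncation and mollification we may take all $v_k$ in $C_c^\infty$. Up to a constant, the expression is the integral of $\prod\widehat{v_k}(\Xi_k)$ over $\Xi_0+\dots+\Xi_d=0$ against
\[\det(q_1q_1^*,\dots,q_dq_d^*)=\det(QQ^*)/d!,\]
where $q_k=q(\Xi_k)$ and $Q=(q_1,\dots,q_d)$. Replacing $q_1$ by $q_0=-q_1-\dots-q_d$ multiplies $Q$ on the right by a real matrix of determinant $-1$. This leaves $\det(QQ^*)$ unchanged.
\end{proof}

\subsection{The potential of a weight}
Let $d\mu=\pi^{-d}e^{-|P|^2}dx\,dP$. The rest of this section is devoted to the following.

\begin{prop}\label{potential}
Let $\Lambda\ge2$ and $w\in C_c^\infty(\R^d)$, with $0\le w\le\Lambda$ and $\|w\|_d\le1$. There is $V:\R^{3d}\to[0,\infty]$ with these properties.
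\begin{enumerate}
\item[(a)] $V$ is the increasing limit of invariant, compactly supported $C^{1,1}$ functions $V_\eps\ge0$ satisfying $\cH V_\eps\le4\Lambda^{-1}I$.
\item[(b)] $V\ge w(x)\log|P|^{-2}-C_w$ for some $C_w<\infty$.
\item[(c)] $\|V\|_{L^d(\mu)}\lesssim\log\Lambda$.
\item[(d)] If $\ell\ge1$ and $w=0$ for $|x_1|<3\ell$, then $\|1_{\{|x_1|\le2\ell\}}V\|_{L^d(\mu)}\lesssim(\log\Lambda)^{1-1/d}$.
\end{enumerate}
\end{prop}

Fix a smooth convex $h$ on $\R$ with $h(v)=0$ for $v\le0$ and $h(v)=v-1$ for $v\ge2$. Then $0\le h'\le1$ and $v-1\le h(v)\le v_+$. For $0<\eps<\rho\le1$ put
\[
\varrho=(\eps^2+|P|^2)^{1/2},\qquad \psi_\eps=w(x)\,h\big(\log(\rho^2/\varrho^2)\big).
\]
Let $\mathcal F$ be the class of continuous functions $v\ge\psi_\eps$ such that $\cH v\le4\Lambda^{-1}I$ in the sense of distributions. It contains all large constants. Set
\[V_\eps=\inf\mathcal F,\qquad \Omega=\{V_\eps>0\},\qquad B=4\Lambda^{-1}I-\cH V_\eps.\]

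\begin{lem}\label{obstacle}
The function $V_\eps$ is invariant, belongs to $\mathcal F\cap C^{1,1}$, and has compact support in $\{|P|\le\Lambda\}$. We have $\det B=0$ a.e.\ on $\Omega\cap\{\psi_\eps=0\}$. If $\rho$ is small enough, independently of $\eps$, then
\begin{equation}\label{mass}
\int_\Omega\det B\,dX\le2\kappa_d.
\end{equation}
\end{lem}

\begin{proof}
The Hessian inequality says that $v-\Lambda^{-1}|P|^2$ is a supersolution of each elliptic operator $\re\operatorname{tr}(M\cH)$ with constant $M>0$. Hence it is a local condition, preserved by minima and by locally uniform limits. It is also preserved by translations and by the rotations of $P$. In particular $V_\eps$ is invariant.

If $v\in\mathcal F$, then $v(\cdot+Y)+\|\nabla\psi_\eps\|_\infty|Y|\in\mathcal F$, so $V_\eps$ is Lipschitz. As $\mathcal F$ is directed downwards, Dini's theorem gives $V_\eps\in\mathcal F$. The function
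\[\tfrac12\big(V_\eps(\cdot+Y)+V_\eps(\cdot-Y)\big)+\|\nabla^2\psi_\eps\|_\infty|Y|^2\]
then belongs to $\mathcal F$, and so majorizes $V_\eps$. Thus $\nabla^2V_\eps$ is bounded below. Its trace is bounded above, and therefore $V_\eps\in C^{1,1}$.

If $x_0$ is far enough from the support of $w$, then $2\Lambda^{-1}|x-x_0|^2\in\mathcal F$, so $V_\eps(x_0,\cdot)=0$. For $\Lambda'\ge\Lambda$ consider
\[v=\Lambda\big((\varrho/\Lambda')^2-1-\log(\varrho/\Lambda')^2\big).\]
We have $v\ge0$, $v\ge\Lambda\log\varrho^{-2}$ and $\cH v\le4\Lambda^{-1}I$. So $v\in\mathcal F$, and $v=0$ where $\varrho=\Lambda'$. This proves the assertion about the support.

Let $X_0$ be a point at which $V_\eps$ has a second order Taylor polynomial $Q$; almost every point is of this kind. Suppose that $V_\eps(X_0)>\psi_\eps(X_0)$ and $B(X_0)>0$. Put $\widetilde Q=Q+\eta(|X-X_0|^2-r^2/2)$. If first $\eta$ and then $r$ are small, we have $\cH\widetilde Q\le4\Lambda^{-1}I$ and $\widetilde Q>\psi_\eps$ on the ball $|X-X_0|\le r$, and $\widetilde Q>V_\eps$ near its boundary. Replacing $V_\eps$ by $\min(V_\eps,\widetilde Q)$ on this ball contradicts minimality at $X_0$. Hence $\det B=0$ a.e.\ on $\{V_\eps>\psi_\eps\}$.

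At the other points of $\Omega$ we have $\psi_\eps>0$, so $\varrho<\rho$, and $V_\eps-\psi_\eps$ attains its minimum. By \eqref{chain} and the product rule, at almost all of them
\[
0\le B\le4\Lambda^{-1}I-\cH\psi_\eps\le w\,\Phi_{\eps^2}+C_w\varrho^{-1}I.
\]
Here and below $C_w$ is independent of $\eps$ and $\rho$. Since $\Phi_{\eps^2}\le4\varrho^{-2}I$, it follows that $\det B\le w^d\det\Phi_{\eps^2}+C_w|P|^{1-2d}$. We integrate over $\operatorname{supp}w\times\{|P|\le\rho\}$ and use \eqref{fs}. The result is at most $\kappa_d+C_w\rho$.
\end{proof}

Fix such a $\rho$. Set $a=2(d+1)$, $L=2\log\Lambda$, and
\[\varphi_0=\log\frac{a+|P|^2}{a+\Lambda^2},\qquad \Phi=\cH\varphi_0=\Phi_a.\]
Then $-L\le\varphi_0\le0$ on $\overline\Omega$.

\begin{lem}\label{comparison}
If $\varphi$ is smooth on $\R^{3d}$, $\Psi=\cH\varphi\ge0$, and $\varphi\le0$ on $\Omega$, then
\[
\int V_\eps^d\det(\Phi^{[d-1]},\Psi)\,dX\le d\,2^dL^{d-1}\int_\Omega|\varphi|\det B\,dX.
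\]
\end{lem}

\begin{proof}
For $\lambda>0$ let $v=V_\eps+\lambda(\varphi_0-L)$ and $E=\Omega\cap\{v>0\}$. Then
\[\{V_\eps>2\lambda L\}\subset E\subset\{V_\eps>\lambda L\}\Subset\Omega.\]
Put $A=4\Lambda^{-1}I+\lambda\Phi$, so that $A-B=\cH v$, and define
\[\mathcal Lu=\sum_{k=0}^{d-2}\det(\cH u,A^{[k]},B^{[d-2-k]},\Psi).\]
The matrices $A,B,\Psi$ are nonnegative and are Hessians of $C^{1,1}_{\rm loc}$ functions. The function $1_\Omega h(nv)$ is $C^{1,1}$ with compact support. So Lemma \ref{sym}, with $v_0=1$, and \eqref{chain} give
\[0=\frac1n\int_\Omega\mathcal L(h(nv))\ge\int_\Omega h'(nv)\,\mathcal Lv.\]
Letting $n\to\infty$, we get $\int_E\mathcal Lv\le0$. Since $\mathcal Lv=\det(A^{[d-1]},\Psi)-\det(B^{[d-1]},\Psi)$ and $A\ge\lambda\Phi$,
\[
\lambda^{d-1}\int_{\{V_\eps>2\lambda L\}}\det(\Phi^{[d-1]},\Psi)\le\int_{\{V_\eps>\lambda L\}}\det(B^{[d-1]},\Psi).
\]
We integrate over $\lambda>0$ and use Lemma \ref{sym} again:
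\[
\frac1{d(2L)^d}\int V_\eps^d\det(\Phi^{[d-1]},\Psi)\le\frac1L\int V_\eps\det(B^{[d-1]},\Psi)=\frac1L\int\varphi\det(B^{[d-1]},\cH V_\eps).
\]
Off $\Omega$ we have $\cH V_\eps=0$ a.e., while on $\Omega$ we have $\varphi\le0$ and $\cH V_\eps\ge-B$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{potential}]
As $\eps\downarrow0$ the obstacles $\psi_\eps$ increase, and so do the $V_\eps$. Their limit $V$ satisfies (a) and (b). From \eqref{fs} and $(d+1)^d\le e^dd!$ we get
\begin{equation}\label{gauss}
\det\Phi\ge\kappa_d\,(2e\pi)^{-d}e^{-|P|^2/2}.
\end{equation}
Lemma \ref{comparison} with $\varphi=\varphi_0$ and \eqref{mass} therefore give $\int V_\eps^d\,d\mu\le2d(4e)^dL^d$. This proves (c).

For (d) take
\[\varphi=-\int_{-2\ell}^{2\ell}\big((x_1-v)^2+|P_1|^2+1\big)^{-1/2}dv.\]
Then $|\varphi|\le4$ where $w\ne0$, so $\int_\Omega|\varphi|\det B\le8\kappa_d$ by Lemma \ref{obstacle}. Moreover $\Psi=(\Delta_X\varphi)e_1e_1^*$, and
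\[\Delta_X\varphi=3\int_{-2\ell}^{2\ell}\big((x_1-v)^2+|P_1|^2+1\big)^{-5/2}dv\gtrsim 1_{\{|x_1|\le2\ell\}}e^{-|P|^2/2}.\]
The entries of $\Phi$ lie in the commutative field $\R+\bj\R$. Hence, by \eqref{fs},
\[\det(\Phi^{[d-1]},e_1e_1^*)=d^{-1}(\Phi^{-1})_{11}\det\Phi\ge\tfrac12\det\Phi.\]
Now Lemma \ref{comparison} and \eqref{gauss} give $\int_{\{|x_1|\le2\ell\}}V_\eps^d\,d\mu\le C^dL^{d-1}$, which is (d).
\end{proof}

\section{Estimates for the Schr\"odinger flow}\label{sec:flow}

Let us set
\[
U_t=e^{(3+it)\Delta/2},\qquad \cT_Rf=\Big(\int_{-R}^R|U_tf|^2\frac{dt}{\jp t}\Big)^{1/2}.
\]
The aim of this section is the following estimate. Its first part will give Theorem \ref{main}, and its second part Theorem \ref{thin}.

\begin{prop}\label{core}
Let $p=p_d$ and $R\ge2$. Then
\begin{equation}\label{core1}
\|\cT_Rf\|_p\lesssim(\log R)^{1/2}\|f\|_p.
\end{equation}
If $R\ge d^2$, $\ell\ge R^{1/2}$ and $f$ is supported in $\{|x_1|\le\ell\}$, then
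\begin{equation}\label{core2}
\|\cT_Rf\|_{L^p(|x_1|>3\ell)}\lesssim(\log R)^{1/p}\|f\|_p.
\end{equation}
\end{prop}

\subsection{An identity for Gaussian averages}
Let $f$ be bounded with compact support, and let $u_0=U_0f$. For $t\in\R$ and $s>0$ define
\[
F(x,y)=F_{t,s}(x,y)=(2\pi)^{-d}\int e^{(y+ix)\cdot\xi-(s+it)|\xi|^2/2}\,\widehat{u_0}(\xi)\,d\xi,
\]
the Segal--Bargmann transform of $U_tf$. Put
\[
g_s=(\pi s)^{-d}e^{-|P|^2/s},\qquad m_v(t,s)=\int v\,|F|^2g_s\,dX.
\]
With $s'=s+3$ and $\sigma=s'+it$, the function $F(\cdot,y)$ is the convolution of $f$ with $(2\pi\sigma)^{-d/2}e^{-(x-iy)\cdot(x-iy)/2\sigma}$, and
\begin{equation}\label{kernel}
\big|e^{-(x-iy)\cdot(x-iy)/2\sigma}\big|^2=\exp\Big(\frac{|y|^2}{s'}-\frac{s'|x-ty/s'|^2}{|\sigma|^2}\Big).
\end{equation}
As $s'>s$, the function $Fg_s^{1/2}$ and all its derivatives have Gaussian decay in $X$, locally uniformly in $(t,s)$.

\begin{lem}\label{identity}
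Let $v\in C^{1,1}_{\rm loc}$ be invariant, with bounded second derivatives. Then
\[
\Big(\partial_t^2+\partial_s^2+\frac1s\partial_s\Big)m_v=\int Y^*(\cH v)\,Y\,g_s\,dX,\qquad Y=\frac12\Big(\nabla_yF+\frac Ps\,F\Big)\in\mathbb H^d.
\]
\end{lem}

\begin{proof}
For a function $v$ which need not be invariant, and $\tau=\tau_1+\bj\tau_2=se^{\bj\theta}$, let
\[M_v(t,\tau)=\int v(x,e^{\bj\theta}P)\,|F_{t,s}|^2g_s\,dX.\]
We show that $\Delta_{t,\tau}M_v$ equals the right side of the formula at $\theta=0$. After a change of variables and integration by parts, both quantities are integrals of $v$ against fixed functions with Gaussian decay. By uniqueness for the Laplace transform, it suffices to take $v=e^{a\cdot x+b\cdot y+c\cdot z}$ with $a,b,c\in\R^d$. Then $Y^*(\cH v)Y=|q^*Y|^2v$, where $q=b+ia+\bj c$.

Put $\zeta=\xi+ia/2$. The Fourier transform in $x$ of $e^{a\cdot x/2}F$ is
\[e^{y\cdot\zeta-(s+it)\zeta\cdot\zeta/2}\,\widehat{u_0}(\zeta),\]
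and $\nabla_y$ acts on it as multiplication by $\zeta$. Its squared modulus, multiplied by $e^{b\cdot y+c\cdot z}g_s$, equals
\[
|\widehat{u_0}(\zeta)|^2\,e^{ta\cdot\xi+sb\cdot\xi+s|q|^2/4}\,(\pi s)^{-d}e^{-|P-s\xi-s(b+\bj c)/2|^2/s}.
\]
Write $d\nu=(2\pi)^{-d}|\widehat{u_0}(\zeta)|^2d\xi$. Plancherel's theorem, applied to $v$ and its rotations, gives
\begin{equation}\label{mv}
M_v=\int e^S\,d\nu,\qquad S=(ta+\tau_1b+\tau_2c)\cdot\xi+|\tau||q|^2/4.
\end{equation}

In $q^*Y$ the complex functions $F$ and $\nabla_yF$ stand to the right of quaternions which do not depend on $x$. So Plancherel's theorem also applies to the two components of $q^*Y$ in $\mathbb C+\bj\mathbb C$. Under the Gaussian above,
\[P/s=\xi+(b+\bj c)/2+Z,\]
where the $2d$ real coordinates of $Z$ are independent and centered, with variance $1/(2s)$. Thus $\frac12(\zeta+P/s)=\xi+q/4+Z/2$. At $\tau=s$ we obtain
\[\int|q^*Y|^2v\,g_s\,dX=\int e^S\,\mathbb E\,|q^*(\xi+q/4+Z/2)|^2\,d\nu.\]
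The expectation is
\[
(a\cdot\xi)^2+\Big(b\cdot\xi+\frac{|q|^2}4\Big)^2+(c\cdot\xi)^2+\frac{|q|^2}{4s}=|\nabla_{t,\tau}S|^2+\Delta_{t,\tau}S.
\]
In view of \eqref{mv}, this completes the proof.
\end{proof}

The same computation with $a=b=c=0$ gives
\begin{equation}\label{moments}
m_1=\|u_0\|_2^2,\qquad m_{|P|^2}=s^2\|\nabla u_0\|_2^2+ds\|u_0\|_2^2\le(s^2+ds)\|f\|_2^2.
\end{equation}

\subsection{A weighted inequality}
We write $\cB f=F_{0,1}$.

\begin{lem}\label{weighted}
Let $w,\Lambda,V$ be as in Proposition \ref{potential}, let $f$ be bounded with compact support, and let $R\ge d$. Then
\[
\int(\cT_Rf)^2w\,dx\le4\int|\cB f|^2V\,d\mu+80R^2\Lambda^{-1}\|f\|_2^2.
\]
\end{lem}

\begin{proof}
We view functions of $(t,s)$ as functions of $(t,\tau)\in\R^3$, with $s=|\tau|$, and we may assume that $m_V(0,1)=\int|\cB f|^2V\,d\mu$ is finite. Apply Lemma \ref{identity} to $V_\eps-\Lambda^{-1}|P|^2$ and let $\eps\downarrow0$. By monotone convergence,
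\[m=m_V-\Lambda^{-1}m_{|P|^2}\]
is superharmonic off the axis $s=0$.

Let $k(t)=\int|U_tf|^2w\,dx$. We insert Proposition \ref{potential}(b) and substitute $P\to\sqrt s\,P$. As $s\to0$, $F_{t,s}(x,\sqrt s\,y)$ tends to $U_tf(x)$ uniformly in $(t,x)$, and it is bounded by $C_fe^{|y|^2/6}$. Hence, uniformly in $t$,
\[m(t,s)\ge(k(t)-o(1))\log(1/s).\]
The Newtonian potential
\[N(t,s)=\frac12\int_{-R}^R\frac{k(t')\,dt'}{((t-t')^2+s^2)^{1/2}}\]
is harmonic off the axis. Since $k\ge0$ is continuous, $N\le(k(t)+o(1))\log(1/s)$ uniformly for $|t|\le4R$. So for $\eta>0$ the superharmonic function $m-N+\eta\log(4R/s)$ tends to $+\infty$ along that part of the axis.

On the sphere of radius $4R$ we have $N\le(6R)^{-1}\int_{-R}^Rk$ and, by \eqref{moments}, $m\ge-20R^2\Lambda^{-1}\|f\|_2^2$. We apply the minimum principle in the ball with the axis removed, and let $\eta\to0$. This gives
\[
m_V(0,1)\ge\int_{-R}^R\Big(\frac1{2\jp t}-\frac1{6R}\Big)k(t)\,dt-20R^2\Lambda^{-1}\|f\|_2^2.
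\]
The bracket is at least $1/(4\jp t)$, because $\jp t\le\sqrt2R$.
\end{proof}

\subsection{Proof of Proposition \ref{core}}
By Stein's interpolation theorem, $e^{\sigma\Delta}$ is a contraction on $L^p$ for $|\arg\sigma|<\pi/p=\frac\pi2-\frac\pi{2d}$; see \cite[Chapter III]{st}. This includes $U_t$ for $|t|\le d/2$, so \eqref{core1} holds when $R\le d/2$. If $d/2\le R\le d^2$, then $\cT_R\le\cT_{d^2}$ and $\log d^2\le4\log R$. We may therefore assume $R\ge d^2$.

By \eqref{moments}, $\|\cB f\|_{L^2(\mu)}\le\|f\|_2$. By \eqref{kernel}, $|\cB f|\le e^{|y|^2/8}e^{2\Delta}|f|$, so $\|\cB f\|_{L^4(\mu)}\le2^{d/8}\|f\|_4$. Since $1/p=(1-\frac2d)\frac12+\frac2d\cdot\frac14$, interpolation gives
\begin{equation}\label{barg}
\|\cB f\|_{L^p(\mu)}\le2^{1/4}\|f\|_p.
\end{equation}
If the input is restricted to $|x_1|\le\ell$ and the output to $|x_1|>2\ell$, the $L^4$ bound gains a factor $e^{-\ell^2/8}$. Under the hypotheses of \eqref{core2} we thus have
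\begin{equation}\label{tail}
\|1_{\{|x_1|>2\ell\}}\cB f\|_{L^p(\mu)}\le2^{1/4}e^{-\sqrt R/4}\|f\|_p.
\end{equation}

Suppose first that $f$ is bounded, supported in a cube of side $R^4$, and $\|f\|_p=1$. Take $\Lambda=R^6$. H\"older's inequality gives $\|f\|_2^2\le R^4$. The kernel of $U_t$ has $L^2$ norm at most $1$, so $(\cT_Rf)^2\le\Lambda$. We estimate $\|\cT_Rf\|_p^2$ by integrating against $w\ge0$ with $\|w\|_d\le1$. The set where $w>\Lambda$ contributes at most $\Lambda\cdot\Lambda^{1-d}\le1$. By approximation we may then assume that $w$ is as in Proposition \ref{potential}. Lemma \ref{weighted}, property (c) and \eqref{barg} yield
\[\int(\cT_Rf)^2w\le4\|V\|_{L^d(\mu)}\|\cB f\|_{L^p(\mu)}^2+80\lesssim\log R.\]
For \eqref{core2} we take $w$ supported in $|x_1|>3\ell$. We use (d) and \eqref{barg} on $|x_1|\le2\ell$, and (c) and \eqref{tail} on the complement. The bound becomes $(\log R)^{1-1/d}=(\log R)^{2/p}$.

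It remains to remove the condition on the cube. For $|t|\le R$, the part of the kernel of $U_t$ in $|x|>R^3$ has $L^1$ norm at most $(2R)^{d/2}e^{-3R^4/16}\le R^{-1}$. Deleting it changes $\cT_R$ by an operator of bounded norm; call the result $\cT'_R$. Let $Q$ be a cube of side $dR^3$, and $Q^*$ the concentric cube of side $(d+2)R^3\le R^4$. On $Q$ we have $\cT_R'f=\cT_R'(f1_{Q^*})$, to which the preceding estimates apply. We raise them to the power $p$ and integrate over all translates of $Q$. This costs only $|Q^*|/|Q|\le e^2$, and completes the proof. \qed

\section{Square function estimates}\label{sec:sq}

\subsection{Two formulas for $\cG^\alpha$}
We use the Mellin transform, as in \cite{co,ks}. For $m\in L^1\cap L^2(du/u)$ let $\widetilde m(\gamma)=\int_0^\infty m(u)u^{-i\gamma}\,du/u$. Plancherel's theorem in $\log r$ gives the pointwise identity
\[
\int_0^\infty|m(-r\Delta)f|^2\frac{dr}r=\frac1{2\pi}\int_\R|\widetilde m(\gamma)|^2\,|(-\Delta)^{i\gamma}f|^2\,d\gamma.
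\]
Taking $m(u)=2\alpha u(1-u)_+^{\alpha-1}$ and $r=t^{-2}$, we obtain
\begin{equation}\label{mellin}
(\cG^\alpha f)^2=\int_\R|(-\Delta)^{i\gamma}f|^2\omega_\alpha(\gamma)\,d\gamma,\qquad
\omega_\alpha(\gamma)=\frac1\pi\Big|\frac{\Gamma(\alpha+1)\Gamma(1+i\gamma)}{\Gamma(\alpha+1+i\gamma)}\Big|^2.
\end{equation}
The product formula for $\Gamma$ shows that $\omega_\alpha$ decreases in $\alpha$. By Stirling's formula, $\omega_\alpha\approx\jp\gamma^{-2\alpha}$ for $1/2<\alpha\le1$. Cauchy's beta integral
\[\int_{-\pi/2}^{\pi/2}e^{-2\beta\gamma}\cos^{2\alpha}\beta\,d\beta=\frac{\pi\,\Gamma(2\alpha+1)}{4^\alpha|\Gamma(\alpha+1+i\gamma)|^2}\]
gives
\begin{equation}\label{cauchy}
\omega_\alpha(\gamma)=\frac{c_\alpha}{2\pi}|\Gamma(1+i\gamma)|^2\int_{-\pi/2}^{\pi/2}e^{-2\beta\gamma}\cos^{2\alpha}\beta\,d\beta,
\end{equation}
where $c_\alpha=2/\int_{-\pi/2}^{\pi/2}\cos^{2\alpha}\beta\,d\beta\approx\alpha^{1/2}$. For $m(u)=ue^{-(1+it)u}$ and $t=\tan\beta$ we have $|\widetilde m(\gamma)|^2dt=|\Gamma(1+i\gamma)|^2e^{-2\beta\gamma}d\beta$. Consequently
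\begin{equation}\label{schr}
(\cG^\alpha f)^2=c_\alpha\int_0^\infty\!\!\int_\R|r\Delta e^{r(1+it)\Delta}f|^2\frac{dt}{\jp t^{2\alpha}}\frac{dr}r.
\end{equation}
These formulas also hold for $d=1$.

\subsection{Multi-scale decomposition}
For a family $g=(g_r)_{r>0}$ let
\[\tn g_p=\Big\|\Big(\int_0^\infty|g_r|^2\frac{dr}r\Big)^{1/2}\Big\|_p.\]
Stein's theorems on symmetric diffusion semigroups \cite[Chapters III and IV]{st} give, with constants independent of $d$,
\begin{equation}\label{stein}
\big\|\sup_{r>0}|e^{r\Delta}f|\big\|_p\lesssim\|f\|_p\quad(p\ge\tfrac43),\qquad
\tn{r\Delta e^{r\Delta}f}_p\le C_p\|f\|_p\quad(1<p<\infty).
\end{equation}
By interpolation, $C_p$ is bounded for $4/3\le p\le4$.

We record three consequences of the Gaussian form of the kernel. First, duality and the maximal inequality show that for any measurable $a(r)\ge0$,
\begin{equation}\label{vv}
\tn{(e^{a(r)\Delta}|g_r|^2)^{1/2}}_p\lesssim\tn g_p,\qquad2\le p\le4.
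\end{equation}
Second, the modulus of the kernel of $e^{\sigma\Delta}$ is $(|\sigma|/\re\sigma)^{d/2}$ times a heat kernel. We use \eqref{vv} with $p=4$, interpolate with $p=2$, and dualize, to get
\begin{equation}\label{crude}
\tn{e^{r\sigma\Delta}g_r}_p\lesssim\frac{|\sigma|}{\re\sigma}\,\tn g_p,\qquad p_d'\le p\le p_d.
\end{equation}
Third, H\"older's inequality, applied to each directional derivative, gives
\begin{equation}\label{grad}
\sqrt a\,|\nabla e^{a\Delta}v|\lesssim(e^{a\Delta}|v|^{3/2})^{2/3}\le(e^{a\Delta}|v|^2)^{1/2}.
\end{equation}

We now combine all frequency scales. They are grouped into blocks of about $\log R$ dyadic scales, in the spirit of \cite{se1}. No further logarithm appears, because \eqref{core1} handles a whole block at once.

\begin{prop}\label{global}
For $p=p_d$ and $R\ge2$,
\[
\Big\|\int_0^\infty\!\!\int_{-R}^R|r\Delta e^{r(1+it)\Delta}f|^2\frac{dt}{\jp t}\frac{dr}r\Big\|_{p/2}\lesssim(\log R)\,\|f\|_p^2.
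\]
\end{prop}

\begin{proof}
Let $f\in\mathcal S$ with $\|f\|_p=1$. Set $g_r=r\Delta e^{r\Delta/2}f$ and $u_{r,t}=e^{r(1/2+it)\Delta}g_r$. We integrate against $w\in C_c^\infty$ with $w\ge0$ and $\|w\|_d=1$. By \eqref{stein}, the function $W=\sup_a(e^{a\Delta}w^{3/2})^{2/3}$ satisfies $\|W\|_d\lesssim1$. By \eqref{stein}--\eqref{grad}, both $\tn{u_{r,t}}_p$ and $\tn{\sqrt r\,\nabla u_{r,t}}_p$ are $O(R)$ for $|t|\le R$. So
\begin{equation}\label{error}
E_{r,t}:=\int|u_{r,t}|\,|\sqrt r\,\nabla u_{r,t}|\,W\,dx\quad\text{satisfies}\quad\int_0^\infty E_{r,t}\frac{dr}r\lesssim R^2.
\end{equation}
Put $K=R^6$, $w^{(n)}=e^{K^n\Delta}w$ and $w_n=w^{(n-1)}-w^{(n+2)}$. For $r\in J_n=[K^n,K^{n+1})$, $n\in\mathbb Z$, we split
\[w=(w-w^{(n-1)})+w^{(n+2)}+w_n.\]

The first term is the divergence of $-\int_0^{K^{n-1}}\nabla e^{a\Delta}w\,da$, which is $O((r/K)^{1/2}W)$ by \eqref{grad}. Hence
\[\Big|\int|u_{r,t}|^2(w-w^{(n-1)})\Big|\lesssim K^{-1/2}E_{r,t}.\]
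For the second term we use $|\nabla w^{(n+2)}|\lesssim(Kr)^{-1/2}W$ and the conservation law $\partial_t|u_{r,t}|^2=-2r\operatorname{div}\operatorname{Im}(\overline{u_{r,t}}\nabla u_{r,t})$. They give
\[\int|u_{r,t}|^2w^{(n+2)}\le\int|u_{r,0}|^2W+CK^{-1/2}\int_{-R}^RE_{r,t'}\,dt'.\]
By \eqref{stein} and \eqref{error}, the integrals of these two bounds with respect to $dr/r$ are $O(1+K^{-1/2}R^3)=O(1)$. After integration in $t$ they contribute $O(\log R)$.

For the third term put $h_r=e^{(r-K^n)\Delta/2}g_r$ and $\lambda=6r/K^n\in[6,6K]$. With $t'=\lambda t$,
\[u_{r,t}=e^{(K^n/3)(3+it')\Delta/2}h_r,\qquad\frac{dt}{\jp t}\le\frac{dt'}{\jp{t'}},\qquad|t'|\le6KR.\]
Estimate \eqref{core1} is invariant under dilations, and by Khintchine's inequality it extends to functions with values in $L^2(J_n,dr/r)$. So, with $H_n=\int_{J_n}|h_r|^2dr/r$, the third term contributes at most
\[
C\log R\sum_n\|w_n\|_d\|H_n\|_{d'}\le C\log R\,\Big(\sum_n\|w_n\|_d^d\Big)^{1/d}\Big\|\sum_nH_n\Big\|_{d'}.
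\]
The last factor is $O(1)$ by \eqref{vv} and \eqref{stein}. The map $w\mapsto(w_n)$ has norm at most $2$ from $L^2$ to $\ell^2(L^2)$ and from $L^\infty$ to $\ell^\infty(L^\infty)$. Since $d\ge2$, the other factor is at most $2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}
Let $p=p_d$ and $1/2<\alpha\le1$. We have
\[\jp t^{1-2\alpha}\lesssim(2\alpha-1)\int_2^\infty1_{\{|t|\le R\}}R^{-2\alpha}dR.\]
So \eqref{schr}, Minkowski's inequality and Proposition \ref{global} give
\[
\|\cG^\alpha f\|_p^2\lesssim(2\alpha-1)\int_2^\infty R^{-2\alpha}\log R\,dR\ \|f\|_p^2\le\frac{\|f\|_p^2}{2\alpha-1}.
\]
For $\alpha\ge1$ we use $\cG^\alpha f\le\cG^1f$. Interpolation with $p=2$ gives the upper bound for $2\le p\le p_d$.

For the lower bound take $f_\eta(x)=e^{ix_1}\chi(\eta x)$ with $0\ne\chi\in\mathcal S$. As $\eta\to0$, $|(-\Delta)^{i\gamma}f_\eta(x/\eta)|\to|\chi(x)|$. By \eqref{mellin} and Fatou's lemma, the $L^p$ norm of $\cG^\alpha$ is at least $(\int\omega_\alpha)^{1/2}$, which is its $L^2$ norm. \qed

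\subsection{Proof of Theorem \ref{main}(ii)}
For a weight $\omega$ on $\R$, let $N_p(\omega)$ be the norm of $f\mapsto(\int|(-\Delta)^{i\gamma}f|^2\omega\,d\gamma)^{1/2}$ on $L^p(\R^d)$. By analytic interpolation,
\begin{equation}\label{interp}
N_p(\omega^{1-\theta}\widetilde\omega^\theta)\le N_{q_0}(\omega)^{1-\theta}N_{q_1}(\widetilde\omega)^\theta,\qquad\frac1p=\frac{1-\theta}{q_0}+\frac\theta{q_1}.
\end{equation}
We may assume $\eps\le1$. Set $\alpha_0=(1+\eps)/2$ and $\alpha_1=(d+\eps)/2$. We first need a classical estimate with polynomial control of the constant.

\begin{lem}\label{far}
For $4\le q<\infty$, $N_q(\omega_{\alpha_1})\le C_\eps(dq)^{3/2}$.
\end{lem}

\begin{proof}
Consider first $d=1$. For $j\ge1$,
\[
\int_{|t|\le2^j}|\partial e^{(1/2+it)\partial^2}g(x)|^2dt\lesssim\int|g(x')|^2\Big\langle\frac{x-x'}{j2^j}\Big\rangle^{-2}dx'.
\]
Indeed, the part of $g$ in $|x-x'|\le j2^j$ is handled by Plancherel's theorem in $t$. For the rest we use Cauchy--Schwarz and the kernel bound $C|x-x'|\exp(-c4^{-j}|x-x'|^2)$. We multiply by $2^{-j(1+\eps)}$, sum, rescale, and apply the result in \eqref{schr} to $g_r=\sqrt r\,\partial e^{r\partial^2/2}f$. This gives
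\[\int(\cG^{\alpha_0}f)^2w\le C_\eps\int\Big(\int_0^\infty|g_r|^2\frac{dr}r\Big)Mw,\]
where $M$ is the Hardy--Littlewood maximal operator on $\R$. Now $\tn g_q\lesssim q\|f\|_q$ by Calder\'on--Zygmund theory, and $M$ has norm $O(q)$ on $L^{(q/2)'}$. So $N_q(\jp\gamma^{-1-\eps})\le C_\eps q^{3/2}$ in one dimension.

For $d\ge2$ we use the method of rotations. Averaging over $e\in S^{d-1}$, we have
\[
(-\Delta)^{i\gamma}=b(\gamma)\,\mathbb E_e|e\cdot D|^{2i\gamma},\qquad b(\gamma)=\frac{\Gamma(\frac12)\Gamma(\frac d2+i\gamma)}{\Gamma(\frac d2)\Gamma(\frac12+i\gamma)}.
\]
Stirling's formula gives $\omega_{\alpha_1}|b|^2\lesssim d^3\jp\gamma^{-1-\eps}$. Minkowski's inequality and the one dimensional bound finish the proof.
\end{proof}

Let $q=2pd/\eps$ and define $\theta$ by $1/p=(1-\theta)/p_d+\theta/q$. Then $0<\theta\le1-1/p$, and
\[(1-\theta)\alpha_0+\theta\alpha_1=\frac d2-\frac dp+\frac{\theta d}q+\frac\eps2\le\frac d2-\frac dp+\eps.\]
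As $\omega_\alpha$ decreases in $\alpha$, it suffices to treat $\alpha=(1-\theta)\alpha_0+\theta\alpha_1$. Put $\beta_0=\pi/(4p)$. We write $\omega_\alpha=\omega^0+\omega^++\omega^-$ by splitting the integral in \eqref{cauchy} into the ranges $|\beta|\le\beta_0$ and $\pm\beta>\beta_0$.

By \eqref{stein} and the Mellin identity, $N_{2p}(e^{-\pi|\gamma|})\le C_p$. Also $N_2(\jp\gamma^{-2})\lesssim1$. Since
\[\omega^0\lesssim\jp\gamma e^{-\pi(1-\frac1{2p})|\gamma|}\le C_p\jp\gamma^{-2}e^{-\pi\frac{p-2}{p-1}|\gamma|},\]
\eqref{interp} gives $N_p(\omega^0)\le C_p$.

In $\omega^+$ we substitute $v=\pi/2-\beta$, so that $0<v<\lambda\pi/2$ with $\lambda=1-\frac1{2p}$. The integrand becomes $k_\alpha(v)=e^{-(\pi-2v)\gamma}\sin^{2\alpha}v$. Define $\kappa$ by $(1-\theta)\kappa+\theta/\lambda=1$; then $1/2\le\kappa\le1$. We have $\sin v\le2\sin\kappa v$. The ratio $\sin v/\sin(v/\lambda)$ is increasing, so it is at most $\cos\beta_0$. Therefore
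\[k_\alpha(v)\lesssim(\cos\beta_0)^{\theta d}\,k_{\alpha_0}(\kappa v)^{1-\theta}\,k_{\alpha_1}(v/\lambda)^\theta.\]
H\"older's inequality now gives $\omega^+\lesssim c_\alpha(\cos\beta_0)^{\theta d}\omega_{\alpha_0}^{1-\theta}\omega_{\alpha_1}^\theta$, and the same holds for $\omega^-(\gamma)=\omega^+(-\gamma)$. By \eqref{interp}, part (i) and Lemma \ref{far},
\[N_p(\omega^\pm)\le C_{p,\eps}\,(1+\theta d)^{1/4}(\cos\beta_0)^{\theta d/2}d^{3\theta}.\]
Both $(1+\theta d)(\cos\beta_0)^{\theta d}$ and $(d^3(\cos\beta_0)^{d/4})^\theta$ are bounded in terms of $p$ alone. This proves (ii). \qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{maximal}]
The function $m(u)=(1-u)_+^\alpha-e^{-u}$ satisfies
\[\widetilde m(\gamma)=\Gamma(-i\gamma)\Big(\frac{\Gamma(\alpha+1)}{\Gamma(\alpha+1-i\gamma)}-1\Big)=O(\jp\gamma^{-1-\alpha}).\]
By Mellin inversion, Cauchy--Schwarz and \eqref{mellin},
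\[\sup_t|\cR_t^\alpha f|\le\sup_r|e^{r\Delta}f|+C\alpha^{-1/2}\cG^{(1+\alpha)/2}f.\]
The upper bound follows from \eqref{stein} and Theorem \ref{main}(i).

For the lower bound we use the usual radial example, and allow constants to depend on $d$. Let $\alpha$ be small, $N=e^{1/\alpha}$, and let $f(x)=|x|^{-(d-1)/2}e^{-i|x|}$ on $N^{d+2}\le|x|\le N^{d+3}$ and $f=0$ elsewhere. The kernel of $\cR_1^\alpha$ is $A|x|^{-(d+1)/2-\alpha}(\cos(|x|-\vartheta)+O(|x|^{-1}))$, with $A\approx1$ and $\vartheta\in\R$. So for $|x|\le N$,
\[
\cR^\alpha_1f(x)=A\int_{S^{d-1}}e^{ix\cdot e}\,de\int_{N^{d+2}}^{N^{d+3}}e^{-i\rho}\cos(\rho-\vartheta)\frac{d\rho}{\rho^{1+\alpha}}+O(N^{-d}).
\]
The radial integral has modulus $\approx1/\alpha$. The norm of the spherical integral in $L^{p_d}(|x|\le N)$ is $\approx(\log N)^{1/p_d}\approx\|f\|_{p_d}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{radial}]
Here constants depend on $\chi_\circ$. We may assume that $p\ge2$, that the supremum equals $1$, and that $\int\chi_\circ^2\,du/u=1$. By Fourier inversion,
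\[\chi_\circ(u)m(u/r)=\int a_r(t)\,ue^{-(1+it)u}dt,\qquad\int|a_r(t)|^2\jp t^{2\alpha}dt\lesssim1.\]
So \eqref{schr} gives $\tn{\chi_\circ(-r\Delta)m(-\Delta)f}_p\lesssim\|\cG^\alpha f\|_p$. In the same expansion of $\chi_\circ$ alone the coefficient decays rapidly. Hence \eqref{stein} and \eqref{crude} give $\tn{\chi_\circ(-r\Delta)g}_{p'}\lesssim\|g\|_{p'}$. The product of these two norms bounds $|\langle m(-\Delta)f,g\rangle|$, and Theorem \ref{main}(i) applies.
\end{proof}

\section{Square function with localized frequency}\label{sec:thin}

In this section we prove Theorem \ref{thin}; constants may depend on $\phi$. Both bounds start from Plancherel's theorem in $\lambda$:
\begin{equation}\label{planch}
\int_\R\Big|\phi\Big(\frac{\lambda+\Delta}\delta\Big)f\Big|^2d\lambda=\frac\delta{2\pi}\int_\R|\widehat\phi(t)|^2\,|e^{it\Delta/\delta}f|^2\,dt.
\end{equation}

\subsection{Upper bound}
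Since $\|S_\delta f\|_2\lesssim\delta^{1/2}\|f\|_2$, by interpolation it suffices to treat $p=p_d$. We first reduce to waves which move in the $x_1$ direction.

Fix $\chi\in C_c^\infty(1/8,9)$ with $0\le\chi\le1$ and $\chi=1$ on $[1/4,8]$. Define $\chi_d$ by $\chi_d(|\xi|^2)=\mathbb E_e\,\chi(\sqrt d\,e\cdot\xi)$, the average being over $e\in S^{d-1}$. A coordinate of $\sqrt d\,e$ is symmetric, with variance $1$ and fourth moment at most $3$. By the Paley--Zygmund and Markov inequalities it lies in $[1/2,4]$ with probability at least $1/12$. So $\chi_d\ge1/12$ on $[1/4,4]$, and $\chi_d'$ is bounded there uniformly in $d$.

Choose $m\in C_c^\infty(1/4,4)$ with $\|m\|_{C^1}\lesssim1$ and $m(u)\chi_d(u)e^{-3u/2}=1$ on $[1/2,5/2]$. Then
\[S_\delta f\le\mathbb E_e\,S_\delta\big(U_0\,\chi(\sqrt d\,e\cdot D)\,m(-\Delta)f\big),\]
and $m(-\Delta)$ is bounded on $L^p$ by Corollary \ref{radial}. By rotation invariance we may take $e=e_1$. We claim that, for $R\ge2$,
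\begin{equation}\label{dyadic}
\Big\|\Big(\frac1R\int_{R/2\le|t|\le R}|U_t\chi(\sqrt dD_1)f|^2dt\Big)^{1/2}\Big\|_p\lesssim(\log R)^{1/p}\|f\|_p.
\end{equation}
Granting this, and using \eqref{core1} for $|t|\le1$, we get from \eqref{planch}
\[\delta^{-1}\|S_\delta\|_{p\to p}^2\lesssim\sum_{j\ge1}2^j\delta\,\jp{2^j\delta}^{-4}j^{2/p}\lesssim\Big(\log\frac1\delta\Big)^{2/p},\]
which is the desired bound.

If $R\le10^4d^2$, then $(\log R)^{1/2-1/p}=(\log R)^{1/(2d)}\lesssim1$, and \eqref{dyadic} follows from \eqref{core1}. Otherwise set $\ell=R/(100\sqrt d)\ge R^{1/2}$. The operator $U_t\chi(\sqrt dD_1)$ is a tensor product. Its factor in $x_2,\dots,x_d$ has norm $O(R)$ on $L^p$, by the interpolation used for \eqref{crude}. Its factor in $x_1$ has kernel
\[
\frac1{2\pi\sqrt d}\int e^{i(x_1v/\sqrt d-tv^2/2d)}e^{-3v^2/2d}\chi(v)\,dv.
\]
Outside $5\ell\le|x_1|\le10^3\ell$, the derivative of the phase has modulus $\gtrsim R/d+|x_1|/\sqrt d$. Since $R/d\ge R^{1/2}$, integration by parts shows that this part of the kernel has $L^1$ norm $O(R^{-2})$. It may thus be removed or restored at the cost of an operator of bounded norm.

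Let $\Sigma_n=\{|x_1-n\ell|\le\ell/2\}$. After the removal, the output on $\Sigma_n$ depends only on the pieces $f1_{\Sigma_{n'}}$ with $4\le|n-n'|\le1001$. It is therefore enough to show, for such pairs, that
\[\big\|\cT_R\big(\chi(\sqrt dD_1)(f1_{\Sigma_{n'}})\big)\big\|_{L^p(\Sigma_n)}\lesssim(\log R)^{1/p}\|f1_{\Sigma_{n'}}\|_p.\]
To the part of $\chi(\sqrt dD_1)(f1_{\Sigma_{n'}})$ in $|x_1-n'\ell|\le\ell$ we apply \eqref{core2}. The remaining part has norm $O(R^{-1})\|f1_{\Sigma_{n'}}\|_p$, because $\ell/\sqrt d\ge R^{1/2}$, and for it \eqref{core1} suffices. This proves \eqref{dyadic}.

\subsection{Lower bound}
We use a product of planar Besicovitch sets, of the type used by Keich \cite{ke}. Let $n=\lfloor\frac14\log_2(1/\delta)\rfloor$, and consider the $2^n$ affine functions
\[l(v)=\sum_{k=1}^n\Big(v-\frac kn\Big)\epsilon_k2^{-k},\qquad\epsilon_k\in\{0,1\}.\]
Their slopes $l'$ lie in $[0,1)$. For $v\ge2$ their values are $2^{-n}$-separated, as one sees from the first digit at which two of them differ. For $0\le v\le1/2$ and $k_0=\lfloor nv\rfloor$, the terms with $k>k_0$ add up to at most $2^{1-k_0}/n$ in modulus. So the $2^{-n}$-neighborhood of the set of values has measure $O(1/n)$.

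Put $\kappa=1/(2\sqrt d)$. To each $(d-1)$-tuple of these functions we associate
\[
T=\{x:|x_k-\kappa l_k(x_d)|<\kappa2^{-n-1}\text{ for }k<d\},\qquad\xi_T=\tfrac{11}{10}(\kappa l_1',\dots,\kappa l'_{d-1},1).
\]
Then $\xi_T$ is parallel to the tube $T$, and $1.2<|\xi_T|^2<1.6$. The sets $T\cap\{2.5\le x_d\le2.7\}$ are disjoint. On each choose a product bump function $0\le a_T\le1$ with $\|a_T\|_2^2\ge c(c\kappa2^{-n})^{d-1}$, whose derivatives of order $k\le2$ are $O_d(2^{kn})$. Set
\[f_T(x)=e^{ix\cdot\xi_T}a_T(\delta x),\qquad E=\delta^{-1}\bigcup_T\big(T\cap\{0\le x_d\le\tfrac12\}\big).\]
Then $|E|\le\delta^{-d}(C\kappa/n)^{d-1}$.

We have $|e^{it\Delta/\delta}f_T(x)|=|(e^{it\delta\Delta}a_T)(\delta x-2t\xi_T)|$. For $-1.1\le t\le-1$, the function $a_T(\delta x-2t\xi_T)$ is supported in $E$, and
\[\|e^{it\delta\Delta}a_T-a_T\|_2=O_d(\delta4^n)\|a_T\|_2=o(1)\|a_T\|_2\]
as $\delta\to0$. The entire function $\widehat\phi$ does not vanish identically on this interval. Moreover, all but a fraction $o(1)$ of the $L^2$ mass of $\widehat{f_T}$ lies in $1.1\le|\xi|^2\le1.9$. So the values $\lambda\notin[1,2]$ contribute $o(\delta)\|f_T\|_2^2$ to the integral of \eqref{planch} over $\R^d$. It follows that, for $\delta\le\delta_0(d,\phi)$,
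\[\int_E(S_\delta f_T)^2dx\gtrsim\delta\|f_T\|_2^2.\]
Averaging over signs, we find $f=\sum_T\pm f_T$ with $\int_E(S_\delta f)^2\gtrsim\delta\|f\|_2^2$. Here $|f|\le1$ and $\|f\|_2^2\ge c\,\delta^{-d}(c\kappa)^{d-1}$. By H\"older's inequality,
\[
\frac{\|S_\delta f\|_p}{\|f\|_p}\gtrsim\delta^{1/2}\Big(\frac{\|f\|_2^2}{|E|}\Big)^{\frac12-\frac1p}\gtrsim\delta^{1/2}(cn)^{(d-1)(\frac12-\frac1p)}.
\]
The last exponent is at most $1/2$, so the constant is independent of $d$. This completes the proof of Theorem \ref{thin}. \qed

\end{document}
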